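\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{Koro}[Theo]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\sHom}{\underline{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\HH}{{\rm HH}_0}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\htau}{\hat\tau}

\title{\bf Graded algebras and the Auslander--Reiten conjecture\\ on stable equivalences in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a finite-dimensional algebra over an algebraically closed field of arbitrary characteristic. We prove that if $A$ is positively graded, or is a graded Frobenius algebra of non-zero degree, then every algebra stably equivalent to $A$ has the same number of non-projective simple modules as $A$. Nothing is assumed about the second algebra or about the equivalence. For the proof, we replace the equivalence by an extension of algebras, and compute its effect on the number of simple modules from two decompositions of a torus, using state sums with values in Witt vectors. Consequently, the Auslander--Reiten conjecture on stable equivalences holds whenever one of the two algebras has homogeneous relations, is a trivial extension, is a block with a normal abelian defect group, or is a block of a symmetric group.
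\end{abstract}

\tableofcontents

\section{Introduction}

Stable equivalences are common in the representation theory of algebras and finite groups, but few of their invariants are known. The Auslander--Reiten conjecture on stable equivalences \cite[Conjecture (5), p.~409]{ARS}, also called the Alperin--Auslander conjecture, predicts that stably equivalent algebras have the same number of non-projective simple modules. Mart\'inez-Villa proved it for representation-finite algebras \cite{M2} and reduced it to self-injective algebras \cite{M3}. It is also known for special biserial algebras \cite{Po,AZ} and for several classes of algebras with representation-finite Frobenius parts \cite{HX,XZ,LX}. For stable equivalences of Morita type, it is equivalent to the invariance of the dimension of Hochschild homology in degree zero \cite{LZZ}.

Gradings were brought to bear on the problem by Rouquier \cite{Ro}. He showed that they can be transported along stable equivalences of Morita type between self-injective algebras. He then proved the conjecture for equivalences given by graded bimodules, under hypotheses which require \emph{both} algebras to be concentrated in non-negative degrees \cite[Section 6]{Ro}. As he also showed, the transported grading need not have this property, even for the principal $2$-blocks of the alternating groups of degrees $4$ and $5$. This leaves the problem of whether a grading on just one of the algebras is enough.

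Our purpose is to show that it is. All gradings below are by $\Z$. An algebra $A$ is \emph{positively graded} if $A_i=0$ for $i<0$ and $A_0$ is semisimple. It is \emph{graded Frobenius of degree $a$} if it has a Frobenius form vanishing on $A_i$ for all $i\ne a$; here negative degrees are allowed. We write $s(A)$ for the number of isomorphism classes of non-projective simple $A$-modules.

\begin{Theo}\label{main}
Let $A$ be a finite-dimensional algebra over an algebraically closed field. Suppose that each block of $A$ is Morita equivalent to a positively graded algebra or to a graded Frobenius algebra of non-zero degree.

$(1)$ If a finite-dimensional algebra $B$ is stably equivalent to $A$, then $s(B)=s(A)$.

$(2)$ If $A$ is self-injective, then every simple-minded system over $A$ has $s(A)$ members.
\end{Theo}

In contrast with \cite{Ro}, the algebra $B$ carries no grading, and the equivalence need not come from a bimodule. In contrast with the other results above, there is no restriction on representation type. Part (2) answers, for these algebras, the question on the size of simple-minded systems discussed in \cite{KL} and \cite[Section 4]{ChX}. The conjecture for two arbitrary ungraded algebras is not settled here.

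\begin{Koro}\label{cor}
Let $A$ and $B$ be stably equivalent finite-dimensional algebras over an algebraically closed field. Then $s(A)=s(B)$ in each of the following cases.

$(1)$ $A$ is given by a quiver with homogeneous relations. This includes monomial algebras, quadratic algebras and basic algebras with radical cube zero.

$(2)$ $A$ is the trivial extension of an arbitrary finite-dimensional algebra.

$(3)$ $A$ is a block of a finite group with a normal abelian defect group.

$(4)$ $A$ is a block of a symmetric group.
\end{Koro}

If, in (3), $B$ is a block and $A$ is its Brauer correspondent, then the equality is a case of Alperin's weight conjecture, a proof of which is given in the recent preprint \cite{OA}. Our statement concerns all algebras $B$ and does not use that work.

The plan of the proof has some resemblance to the work of Chen and Xi on tilting modules \cite{CX}. They realize an abstract triangulated category by an ordinary ring, the endomorphism ring of a projective generator of a suitable abelian category. They control an inclusion of rings $R\subseteq S$ by means of $S/R$, and obtain numerical information by decomposing one object in two ways. Our proof has three loosely analogous steps, although we do not use their theorems. A stable equivalence is first replaced by an inclusion $A\subseteq\Gamma$ for which $\Gamma/A$ is a projective bimodule. To this inclusion we attach a state sum on a torus, and we then compare a square decomposition of the torus with a hexagonal one.

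Several ideas are borrowed. Our abelian category is an explicit form of Laudal's non-commutative deformations \cite{La}, applied to the reconstruction problem of Rickard and Rouquier \cite{RR}. State sums of Frobenius algebras come from lattice field theory \cite{FHK}, and the comparison of the two lattices was suggested by the ``$1/12$-axiom'' in genus one (see \cite{LS}). Such a comparison gives an identity in the ground field, which in characteristic $p$ is only a congruence. To obtain an equality of integers, we pass to tori with large $p$-groups of translations, use congruences of the kind that underlie Witt vectors \cite{DS}, and take maxima of height functions.

The contents are arranged as follows. Section \ref{s2} fixes notation and states the known results that we need. In Section \ref{s3}, we pass from simple-minded systems to graded extensions of algebras. The state sums are constructed in Section \ref{s4} and computed in Section \ref{s5}. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{s6}, and Section \ref{s7} contains an example and two questions.

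\section{Preliminaries}\label{s2}

This section collects the facts on stable equivalences and gradings which will be used later.

\subsection{Conventions}

Algebras and modules are finite-dimensional, and modules are left modules. Except in Definition \ref{ext} and in Sections \ref{s4} and \ref{s5}, the ground field $k$ is algebraically closed. A stable equivalence is a $k$-linear equivalence between module categories modulo projectives. The number of all isomorphism classes of simple $A$-modules is denoted by $\ell(A)$. For an $A$-bimodule $X$, we put $\HH(A,X)=X/\langle ax-xa\rangle$ and $\HH(A)=\HH(A,A)$. A Frobenius form is a linear form $\tau$ such that the pairing $(x,y)\mapsto\tau(xy)$ is non-degenerate.

\subsection{Stable equivalences}

A \emph{node} is a simple module, neither projective nor injective, such that the almost split sequence starting in it has a projective middle term. Choose an idempotent $e\in A$ such that ${\rm add}(Ae)$ consists of the projective modules which remain projective under all powers of the Nakayama functor. The self-injective algebra ${\rm Fr}(A)=eAe$ is the \emph{Frobenius part} of $A$. The following reductions are due to Mart\'inez-Villa (see also \cite{XZ}).

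\begin{Lem}\label{mv}
$(1)$ {\rm\cite{M1,M3}} Let $I$ be the sum of the submodules of ${}_AA$ which are nodes, and let $J$ be the left annihilator of $I$. Then $A'=\left(\begin{smallmatrix}A/I&0\\ I&A/J\end{smallmatrix}\right)$ has no nodes, is stably equivalent to $A$, and satisfies $s(A')=s(A)$.

$(2)$ {\rm\cite[Section 2]{M3}} Let $A$ and $B$ be stably equivalent algebras without nodes or simple blocks. Then ${\rm Fr}(A)$ and ${\rm Fr}(B)$ are stably equivalent, and $s(A)-s({\rm Fr}(A))=s(B)-s({\rm Fr}(B))$.
\end{Lem}

The next lemma combines Rickard's theorem on exact functors \cite[Theorem 3.2]{Ri} with standard properties of stable equivalences of Morita type \cite{DM,Liu} (see also \cite[Lemma 3.1]{HX}).

\begin{Lem}\label{morita}
Let $A$ and $B$ be self-injective algebras without simple blocks, with $A$ indecomposable. Suppose that an exact $k$-linear functor from $B$-modules to $A$-modules preserves projectives and induces a stable equivalence. Then $B$ is indecomposable. Moreover, there are indecomposable bimodules ${}_AM_B$ and ${}_BM'_A$, projective on both sides, with bimodule isomorphisms
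$$\Hom_A(M,A)\simeq M'\simeq\Hom_{B^{\rm op}}(M,B),$$
$$M\otimes_BM'\simeq A\oplus(\mbox{projective}),\qquad M'\otimes_AM\simeq B\oplus(\mbox{projective}).$$
\end{Lem}

\subsection{Graded self-injective algebras}

\begin{Lem}\label{regrade}
An indecomposable, non-simple, positively graded self-injective algebra $A$ is Morita equivalent to a graded Frobenius algebra of non-zero degree.
\end{Lem}

\begin{proof}
We may assume that $A$ is basic, with primitive orthogonal idempotents $e_i\in A_0$. There is a permutation $\sigma$ such that the one-dimensional socle of $Ae_i$ lies in $e_{\sigma i}A_{a_i}e_i$, where $a_i>0$. Choose a linear form which is non-zero on each of these socles, and which vanishes on $e_jA_de_i$ unless $(j,d)=(\sigma i,a_i)$. It is a Frobenius form, and it pairs $e_jA_de_i$ perfectly with $e_{\sigma i}A_{a_i-d}e_j$. Using this twice, we get
$$\dim e_jA_de_i=\dim e_{\sigma j}A_{d+a_j-a_i}e_{\sigma i}.$$
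Let $r$ be the order of $\sigma$, and put $b_i=\sum_{l=0}^{r-1}a_{\sigma^li}$. The graded dimension of $e_jAe_i$ is then invariant under the shift by $b_j-b_i$. As $A$ is indecomposable, all $b_i$ are equal to one number $b>0$. The numbers $ra_i-b$ add up to zero on each orbit of $\sigma$, so there are integers $c_i$ with $ra_i+c_{\sigma i}-c_i=b$. If $e_jA_de_i$ is given the new degree $rd+c_j-c_i$, then $A$ becomes graded Frobenius of degree $b$.
\end{proof}

\section{Simple-minded systems and extensions of algebras}\label{s3}

In this section, we reduce the counting of simple modules to a question about a graded inclusion of algebras.

\subsection{Realization by an algebra}

Let $A$ be self-injective, so that its stable category is triangulated. Modules $S_1,\dots,S_r$ form a \emph{simple-minded system} \cite{KL} if $\dim\sHom_A(S_i,S_j)=\delta_{ij}$, and if they generate the stable category under extensions and direct summands. The following observation is from \cite{KL}; we include a short proof.

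\begin{Lem}\label{sms}
A stable equivalence $U$ from a self-injective algebra $B$ to $A$ sends the non-projective simple $B$-modules to a simple-minded system.
\end{Lem}

\begin{proof}
Only generation needs a proof. We show by induction on the length of $X$ that $UX$ is generated. We may assume that $X\neq0$ has no projective summand. Then an epimorphism $f:X\to L$ onto a simple module is stably non-zero. In a triangle $Y\to X\to L\to Y[1]$ with $L$ indecomposable and $X\to L$ non-zero, the map $Y\to X$ is a right minimal weak kernel of $X\to L$. Such weak kernels are unique up to isomorphism and are preserved by $U$. Hence $UX$ is an extension of $UL$ by $U({\rm Ker}f)$.
\end{proof}

\begin{Prop}\label{real}
Let $S_1,\dots,S_r$ be a simple-minded system over $A$. There are a self-injective algebra $B$ without simple blocks, with $\ell(B)=r$, and an exact $k$-linear functor from $B$-modules to $A$-modules which preserves projectives and induces a stable equivalence.
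\end{Prop}

\begin{proof}
{\bf Step (1).} We construct an abelian category. For each $i,j$, choose a complement $K_{ij}$ to the space of inner derivations in $\Hom_k(A,\Hom_k(S_i,S_j))$. For tuples $X=(X_1,\dots,X_r)$ and $Y$ of finite-dimensional vector spaces, put
$$FX=\bigoplus_iS_i\otimes_kX_i,\qquad K(X,Y)=\bigoplus_{i,j}K_{ij}\otimes_k\Hom_k(X_i,Y_j).$$
We regard $K(X,Y)$ as a subspace of $\Hom_k(A,\Hom_k(FX,FY))$, and denote the obvious action of $A$ on $FX$ by $\rho^0$.

An object of $\mathcal A$ is a tuple $X$ with an action $\rho_X$ of $A$ on $FX$ satisfying two conditions. First, $\rho_X-\rho^0\in K(X,X)$. Second, there is a chain of subtuples $0=X^0\subseteq\dots\subseteq X^l=X$ with $(\rho_X-\rho^0)(A)FX^i\subseteq FX^{i-1}$. A morphism is a tuple $f$ of linear maps such that $Ff$ is $A$-linear. Both conditions pass to kernels and cokernels. So $\mathcal A$ is a Hom-finite abelian length category, and $F$ is an exact functor to $A$-modules. The simple objects are the one-dimensional tuples $L_1,\dots,L_r$, and $FL_i=S_i$.

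\smallskip
{\bf Step (2).} The map $\Ext^1_{\mathcal A}(X,Y)\to\Ext^1_A(FX,FY)$ is surjective. Indeed, every derivation $A\to\Hom_k(FX,FY)$ which lies in $K(X,Y)$ defines an extension in $\mathcal A$. It therefore suffices to move a given derivation into $K(X,Y)$ by adding an inner one. Filter the maps of tuples by the conditions $f(X^i)\subseteq Y^{i-q}$ for all $i$. This induces finite filtrations on $\Hom_k(FX,FY)$ and on $\Hom_k(A,\Hom_k(FX,FY))$. If $g$ has filtration $q$, then $\rho_Yg-g\rho_X$ agrees with $\rho^0g-g\rho^0$ modulo filtration $q+1$. Every map $A\to\Hom_k(FX,FY)$ of filtration $q$ is the sum of an element of $K(X,Y)$ and of $\rho^0g-g\rho^0$ for such a $g$. Successive corrections prove the claim.

\smallskip
{\bf Step (3).} For all $X$ and $Y$, the map $\Hom_{\mathcal A}(X,Y)\to\sHom_A(FX,FY)$ is surjective, and the map in Step (2) is injective. For simple objects, these assertions follow from the definition of a simple-minded system and from the choice of $K_{ij}$. In general, they follow together by induction on the lengths of $X$ and $Y$, using the four lemma on the long exact sequences.

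\smallskip
{\bf Step (4).} The essential image of $F$ in the stable category is closed under extensions by Step (2). It is closed under summands by Step (3) and lifting of idempotents. So it is the whole stable category. Choose $Y_i$ with $FY_i$ stably isomorphic to $\Omega S_i$. By Step (2), there is an extension $0\to Y_i\to Q_i\to L_i\to0$ with $FQ_i$ projective. By Step (3), $Q_i$ is both projective and injective in $\mathcal A$. Thus $\bigoplus Q_i$ is a projective generator, and $\mathcal A$ is the module category of a self-injective algebra $B$. The functor $F$ preserves projectives, so no $L_i$ is projective. The induced triangle functor between the stable categories is dense and bijective on $\Ext^1$, and is therefore an equivalence.
\end{proof}

\subsection{Stable extensions}

Let $A\subseteq\Gamma$ be algebras over any field, with the same identity. Let $\tau$ be a Frobenius form on $A$, and let $E:\Gamma\to A$ be a bimodule projection. Consider the conditions

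\smallskip
(E1) $\tau E$ is a Frobenius form on $\Gamma$;

(E2) $P={\rm Ker}\,E$ is a projective $A$-bimodule.
\smallskip

\noindent If they hold, then $v\mapsto E(v\,-)$ identifies $\Gamma$ with $\Hom_{A^{\rm op}}(\Gamma,A)$. Hence $u\otimes v\mapsto uE(v\,-)$ is an isomorphism $\Gamma\otimes_A\Gamma\to\End_{A^{\rm op}}(\Gamma)$. Let $\kappa$ correspond to the identity, and $\kappa_P$ to the projection $\Pi=1-E$. Then
$$\kappa=1\otimes1+\kappa_P,\qquad x\kappa=\kappa x\quad(x\in\Gamma),\qquad (E\otimes1)\kappa=1\otimes1.$$
The image $z$ of $\kappa$ under the multiplication map $\mu:\Gamma\otimes_A\Gamma\to\Gamma$ is central.

\begin{Def}\label{ext}
We call $A\subseteq\Gamma$ a \emph{stable extension} if (E1) and (E2) hold and $z-1$ is nilpotent. It is \emph{graded of degree $a$} if $\Gamma$ is graded, $A$ and $P$ are graded subspaces, and $\tau$ vanishes outside $A_a$.
\end{Def}

The next proposition adapts the description of stable equivalences by ring extensions in \cite{DM} and the transport of gradings in \cite{Ro}.

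\begin{Prop}\label{gamma}
In the situation of Lemma \ref{morita}, suppose that $A$ is graded Frobenius of non-zero degree. After multiplying its grading by a positive integer, there is a graded stable extension $A\subseteq\Gamma$ of non-zero degree with $\Gamma$ Morita equivalent to $B$.
\end{Prop}

\begin{proof}
{\bf Step (1).} The module $M_B$ is a projective generator, so $\Gamma=\End_{B^{\rm op}}(M)\simeq M\otimes_BM'$ is Morita equivalent to $B$. The centralizer $C$ of $A$ in $\Gamma$ is local, since it is the endomorphism ring of the bimodule $M$. There are isomorphisms of $\Gamma$-$A$-bimodules
$$\Hom_A(\Gamma,A)\simeq\Hom_B(M',\Hom_A(M,A))\simeq\Hom_B(M',M')\simeq\Gamma.$$
So there is an $A$-bimodule map $E:\Gamma\to A$ such that every left $A$-linear map $\Gamma\to A$ is $E(-\,y)$ for a unique $y\in\Gamma$. Call such an $E$ \emph{non-degenerate}. The bimodule maps correspond to the elements $y\in C$, and the non-degenerate ones to the units of $C$.

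We claim that $E(1)$ is a unit of the local ring $Z(A)$. As $A$ is a bimodule summand of $\Gamma$, there is $y\in C$ with $E(y)=1$. Then $E(-\,y)$ splits the natural map $A\to\Gamma$. By the Krull--Schmidt theorem, $\Gamma=A\oplus P'$ with $P'$ projective. Write $y=y_1+y_2$ accordingly. Multiplication by $E(y_2)$ on the non-projective bimodule $A$ factors through $P'$, so $E(y_2)$ is not a unit. Hence $E(y_1)=y_1E(1)$ is a unit, as claimed.

After dividing $E$ by $E(1)$, we get a projection satisfying (E1) and (E2). The $A$-bimodule map $x\mapsto(z-1)x=\mu(\Pi\otimes1)(\kappa x)$ factors through the projective $A$-bimodule $P\otimes_A\Gamma$. As $\Gamma$ is not a projective $A$-bimodule, $z-1$ is not a unit. Since $Z(\Gamma)$ is local, $z-1$ is nilpotent. Thus every non-degenerate $E$, once normalized, gives a stable extension.

\smallskip
{\bf Step (2).} We extend the grading to $\Gamma$. Choose a grading on the projective bimodule $P$. Let $\mathcal X$ be the affine scheme of associative multiplications on $A\oplus P$ which extend its $A$-bimodule structure. Let $U$ be the group of bimodule automorphisms of $A\oplus P$ fixing $1$. It is open in an affine space, hence smooth and connected, and it acts on $\mathcal X$.

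A tangent vector to $\mathcal X$ at $\mu$ is a normalized Hochschild $2$-cocycle $\xi:\Gamma\otimes_A\Gamma\to\Gamma$. Write $\kappa z^{-1}=\sum u\otimes v$. Then $\xi$ is the coboundary of the bimodule map $x\mapsto\sum u\,\xi(v,x)$, which vanishes on $1$. So the orbit map is surjective on tangent spaces, and $U\mu$ is open in $\mathcal X$.

The grading gives an action of $k^\times$ on $\mathcal X$ which normalizes $U$. Being connected, $k^\times$ preserves the irreducible component $\overline{U\mu}$, and hence its unique open orbit. Thus every grading automorphism of $A$ extends to $\Gamma$. The algebraic group of pairs consisting of a scalar and such an extension therefore maps onto $k^\times$, and so does a maximal torus of it \cite[11.14]{Bo}. A suitable cocharacter of this torus defines a grading on $\Gamma$ extending a positive multiple of the grading on $A$.

\smallskip
{\bf Step (3).} The homogeneous components of $E$ for this grading are bimodule maps $E_d=E(-\,y_d)$ with $\sum y_d=1$. Since $C$ is local, some $E_d$ is non-degenerate. By Step (1), $E_d(1)$ is a homogeneous unit, so $d=0$. The projection $E_0(1)^{-1}E_0$ has all the required properties.
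\end{proof}

For stable extensions, the criterion of \cite{LZZ} takes the following form.

\begin{Lem}\label{count}
A stable extension over $k$ satisfies $\ell(\Gamma)-\ell(A)=\dim\HH(\Gamma)-\dim\HH(A)$.
\end{Lem}

\begin{proof}
Since $z$ is a unit, $\Gamma\otimes_A\Gamma\simeq\Gamma\oplus Q$ with $Q={\rm Ker}\,\mu$. As an $A$-$\Gamma$-bimodule, $Q\simeq P\otimes_A\Gamma$ is projective. So $Q$, being a summand of $\Gamma\otimes_AQ$, is a projective $\Gamma$-bimodule.

For a projective $A$-bimodule $X$, the trace of $X\otimes_A-$ on the Grothendieck group of projective modules is $\dim\HH(A,X)$. Indeed, both numbers are $\dim fAe$ for $X=Ae\otimes_kfA$. The two composites of induction and restriction have equal traces, whence
$$\ell(A)+\dim\HH(A,P)=\ell(\Gamma)+\dim\HH(\Gamma,Q).$$
On the other hand, $\HH(A,\Gamma)\simeq\HH(\Gamma,\Gamma\otimes_A\Gamma)$ gives
$$\dim\HH(A)+\dim\HH(A,P)=\dim\HH(\Gamma)+\dim\HH(\Gamma,Q).$$
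The lemma follows by subtraction.
\end{proof}

\section{State sums with values in Witt vectors}\label{s4}

Throughout this section, $A\subseteq\Gamma$ is a graded stable extension of degree $a$ over a \emph{finite} field $\F$ of characteristic $p$. We write $\tau$ also for $\tau E$. Let $W$ be the ring of Witt vectors of $\F$. It is a discrete valuation ring of characteristic zero with $W/pW=\F$.

\subsection{The tensors}

Define the Nakayama automorphism $\nu$ of $\Gamma$ by $\tau(xy)=\tau(y\nu(x))$. It preserves $A$, $P$, $\tau$ and the grading, and it has finite order $m$. Put
$$\hat\Gamma=\bigoplus_{w\in\Z/m}\Gamma t^w,\qquad tx=\nu(x)t,\qquad t^m=1,\qquad\deg t=0,$$
and define $\hat A$ and $\hat P$ similarly. Let $\htau(xt^w)$ be $\tau(x)$ for $w=1$ in $\Z/m$, and zero otherwise. Then $\htau$ is a symmetric Frobenius form on $\hat\Gamma$, for which $\hat A$ and $\hat P$ are orthogonal.

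For $X\in\{A,P,\Gamma\}$, put $c_X^w=\sum b\otimes b^*$, where $b$ runs through a basis of $Xt^w$ and $b^*$ through the dual basis of $Xt^{1-w}$. This tensor has degree $a$, its flip is $c_X^{1-w}$, and $c^w_\Gamma=c^w_A+c^w_P$. For $x\in\Gamma t^{1-w}$ and $y\in\Gamma t^w$, we have
\begin{equation}\label{contr}
\sum\htau(xb)\,\htau(b^*y)=\htau(xy),
\end{equation}
provided that $X=\Gamma$, or that $X=A$ and one of $x,y$ lies in $\hat A$. Unless stated otherwise, $\alpha$ and $\beta$ run through bases of $A$. For $x\in A$, we have
\begin{equation}\label{slide}
\sum x\alpha\otimes\alpha^*=\sum\alpha\otimes\alpha^*x,\qquad\sum\beta x\otimes\beta^*=\sum\beta\otimes x\beta^*.
\end{equation}
The projectivity of $P$ enters through the following form of Higman's criterion.

\begin{Lem}\label{theta}
There is a tensor $\theta=\sum\theta'\otimes\theta''\in P\otimes_\F Pt^{-1}$ of degree $-a$ such that
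$$\sum\alpha\theta'\beta\otimes\beta^*\theta''\alpha^*=c_P^{u+v}$$
whenever $\alpha$ and $\beta$ run through bases of $At^u$ and $At^v$, respectively.
\end{Lem}

\begin{proof}
Multiplication by powers of $t$ reduces the assertion to $u=v=0$. Write $\alpha^*=t\alpha^\circ$ and $\beta^*=\beta^\bullet t$. Then $x=\sum\alpha\,\tau(\alpha^\circ x)=\sum\beta\,\tau(x\beta^\bullet)$ for $x\in A$. Choose a dual basis for the projective bimodule $P$, consisting of elements $\theta'_i\in P$ and bimodule maps $f_i:P\to A\otimes_\F A$. Define $\theta_i''\in Pt^{-1}$ by $\htau(t\theta''_ity)=(\tau\otimes\tau)f_i(y)$ for all $y\in P$. For $x\in P$, we get
$$\sum\alpha\theta_i'\beta\;\htau(\beta^*\theta_i''\alpha^*x)=\sum\alpha\theta_i'\beta\;(\tau\otimes\tau)f_i(\alpha^\circ x\beta^\bullet)=x.$$
This is the required identity. It still holds for the component of $\theta$ of degree $-a$.
\end{proof}

As a consequence, we have
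\begin{equation}\label{formulas}
\Pi(x)=\sum\alpha\theta'\beta\;\htau(\theta''\alpha^*x\beta^*)\quad(x\in\Gamma),\qquad\kappa_P=\sum\beta^*\theta''\otimes\theta'\beta\in P\otimes_AP.
\end{equation}
The first formula is immediate. The second follows from $E(y)t=\sum\alpha^*\htau(\alpha yt)$, which gives $\sum\beta^*\theta''E(\theta'\beta x)t=\Pi(x)t$.

\subsection{Networks and heights}

Let $\T=\R^2/L$ be a flat torus. Graphs are finite, have no isolated vertices, and are embedded in $\T$ with polygonal edges. A \emph{marked edge} is an oriented edge with a base point inside one of its straight pieces, together with a \emph{marking}. The marking is a lift $\varphi\in\R/2\pi m\Z$ of the direction angle at the base point.

\begin{Def}
A \emph{network} is a graph each of whose edges is either marked, or \emph{ordinary} and labelled by $A$, $P$ or $\Gamma$. We require that each face be an open disc whose boundary contains exactly one side of a marked edge.
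\end{Def}

Walk once around a face, starting at its base point and keeping the face on the left. Let $\omega$ be the angle turned so far. It starts at $0$ and ends at $2\pi$; at a corner with interior angle $\vartheta$, it changes by $\pi-\vartheta$. Orient each half-edge towards its vertex, and indicate values on its left and right sides by the subscripts $l$ and $r$. Then the numbers $\omega_l-\omega_r$
\begin{itemize}
\item are opposite on the two halves of an ordinary edge;
\item equal $-2\pi$ on both halves of a marked edge;
\item add up to $(2-n)\pi$ at a vertex of valence $n$.
\end{itemize}
On a face lying to the left of its marked edge, put $\psi=\varphi+\omega$. On a face lying to the right, put $\psi=\varphi-\pi+\omega$. For a half-edge $e$, define
$$w(e)=\frac{\psi_l-\psi_r}{2\pi}+\frac12\in\Z/m.$$
These values add up to $1$ at each vertex and on each ordinary edge. On a marked edge, they are $0$ at the head and $-1$ at the tail.

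We place $c_X^w$ on an edge labelled by $X$ whose halves have values $w$ and $1-w$. We place $\theta$ on each marked edge, with $\theta'$ at the head. At each vertex we place the form $\htau(x_1\cdots x_n)$, with the half-edges read counterclockwise.

Fix a basis of $\hat\Gamma$ consisting of homogeneous elements of the spaces $At^w$ and $Pt^w$. A \emph{state} assigns to each half-edge $e$ a basis element in $\Gamma t^{w(e)}$, whose degree we denote by $d(e)$. We require that these degrees add up to $a$ at each vertex and on each ordinary edge, and to $-a$ on each marked edge. A state selects a coordinate of each edge tensor and a value of each vertex form. Its \emph{weight} is the product in $W$ of the Teichm\"uller representatives of these scalars. Assignments violating the degree conditions would have weight zero.

Pull a state back to $\R^2$. A \emph{height function} is a real function $h$ on the faces such that
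$$h_l-h_r+\frac{a}{2\pi}(\omega_l-\omega_r)=d(e)-\frac a2$$
for each half-edge $e$. By the three properties of $\omega$, the two halves of an edge prescribe the same jump of $h$, and the jumps around a vertex add up to zero. So $h$ exists and is unique up to a constant.

For a marked edge $x$, let $h(x)$ be the height of its left face. The quantity $h+a(\omega-\psi)/2\pi$ is constant on each face and changes by an integer across each edge. Hence
\begin{equation}\label{angle}
h(x)-\frac{a}{2\pi}\varphi(x)\pmod\Z\quad\mbox{is independent of }x.
\end{equation}
In particular, translation by $\lambda\in L$ adds an integer $j(\lambda)$ to $h$. We call $j\in\Hom(L,\Z)$ the \emph{period} of the state. If $j=0$, then $h$ is defined on $\T$.

We shall use the following two consequences of the definitions.

\smallskip
(H1) An orientation-preserving Euclidean motion preserves weights and heights, provided that its angle of rotation is added to all markings.

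(H2) Deform the network and the lattice $L$ continuously, and let the markings follow. Then the states, their weights and their periods do not change. By (\ref{angle}), up to a common constant, $h(x)$ increases by $a\vartheta/2\pi$ if the direction of $x$ turns through the angle $\vartheta$.
\smallskip

An \emph{observable} $\Phi$ is an integer-valued function of the set of marked edges, of the period $j$ and, when $j=0$, of the differences $h(x)-h(y)$ for marked edges $x,y$. For a network $\mathcal N$, put
$$Z(\mathcal N,\Phi)=\sum_{\rm states}\Phi\cdot{\rm weight}\ \in W.$$

\subsection{Congruences}

Let $H$ be a finite $p$-group of translations of $\T$ preserving $\mathcal N$, with its labels and markings, and preserving $\Phi$. Each of the following moves is performed on a whole $H$-orbit of edges whose image in $\T/H$ is not a loop.

\smallskip
(M1) Contract a $\Gamma$-edge, or an $A$-edge one of whose ends meets only $A$-edges.

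(M2) Replace a $P$-edge by a marked edge, with any marking, and by two $A$-edges with the same ends, one on each side of it. The observable ignores the new marked edge.

\begin{Lem}\label{moves}
These moves do not change $Z(\mathcal N,\Phi)$ modulo $p|H|$.
\end{Lem}

\begin{proof}
The move takes place in a small disc in $\T/H$ around the edge and its ends. The preimage of this disc consists of $|H|$ disjoint discs. The angle through which the boundary of a face turns while crossing one of them is not affected by the move. Thus $\omega$ and $w$ are unchanged outside the discs. The period and the relevant heights can be computed, both before and after the move, by collapsing each disc to a vertex.

Summation inside one disc gives a $W$-valued multilinear form $f$ in the outgoing half-edges, supported in total degree $a$. Therefore $Z(\mathcal N,\Phi)=\Xi(f,\dots,f)$, where $\Xi$ is $W$-multilinear, has one argument for each disc, and is invariant under $H$. By (\ref{contr}) or Lemma \ref{theta}, the move replaces $f$ by a form $f+pg$.

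Expand $\Xi(f+pg,\dots,f+pg)$ according to the set $S\subseteq H$ of arguments at which $pg$ is chosen. If $S\ne\emptyset$ has a stabilizer of order $p^s$, then $|S|\ge p^s\ge s+1$. So the orbit of $S$ contributes a multiple of $p^{-s}|H|\cdot p^{s+1}=p|H|$.
\end{proof}

\begin{Lem}\label{complete}
Let $T$ be a non-empty $H$-invariant graph all of whose edges are marked, and let $\Phi$ be $H$-invariant. Then $T$ can be completed to an $H$-invariant network $\mathcal N$ by adding $A$-edges. The class
$$Z(T,\Phi)=Z(\mathcal N,\Phi)\pmod{p|H|}$$
does not depend on the completion. It is zero if $T$ has a vertex of valence one.
\end{Lem}

\begin{proof}
Cut $\T/H$ along the image of $T$. Each piece $\Sigma$ is a compact surface with non-empty boundary, and each boundary circle contains base points. Between consecutive base points lies one corner of $T$. Triangulate $\Sigma$ with the base points as vertices; if $\Sigma$ is a disc with at most two base points, leave it as a single polygon. The dual graph, with one edge running to each corner, gives a completion.

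Conversely, take any completion. By inverses of (M1), we can arrange that exactly one $A$-edge ends in each corner of $T$, and that its other end is an interior vertex of $\Sigma$. By (M1) and its inverse, we can then remove the interior vertices of valence one or two and make the others trivalent, apart from the single vertex in the two exceptional discs. As every face is a disc with one base point, the result is dual to a triangulation. Any two triangulations of $\Sigma$ with the given vertices are related by isotopies and flips \cite{Ha}. A flip is a move (M1) followed by the inverse of such a move. So Lemma \ref{moves} and (H2) prove the independence.

At a vertex of valence one in $T$, the vertex form is evaluated on $\hat P\hat A$, where $\htau$ vanishes.
\end{proof}

Now let $G$ be a finite $p$-group of translations. Let $\mathcal G$ be a $G$-invariant graph all of whose edges are marked, and let $\Phi$ be a $G$-invariant observable on its subgraphs. Define
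$$\langle\Phi\rangle_{\mathcal G}=\sum_T[G:G_T]\,Z(T,\Phi)\ \in W/p|G|W.$$
Here $T$ runs through representatives of the $G$-orbits of non-empty sets of edges, and $Z(T,\Phi)$ is formed with $H$ equal to the stabilizer $G_T$. For a subgroup $G'\subseteq G$, the reduction of $\langle\Phi\rangle_{\mathcal G}$ modulo $p|G'|$ is the sum formed with $G'$.

\begin{Lem}\label{shrink}
Let $O$ be a $G$-orbit of edges of $\mathcal G$ whose image in $\T/G$ is not a loop. Let $\mathcal G'$ arise from $\mathcal G$ by an equivariant deformation which shrinks the edges in $O$ to points. Given a $G$-invariant observable $\Phi'$ for $\mathcal G'$, define $\Phi$ by omitting the edges in $O$, changing the remaining heights as in {\rm(H2)}, and applying $\Phi'$. Then $\langle\Phi\rangle_{\mathcal G}=\langle\Phi'\rangle_{\mathcal G'}$.
\end{Lem}

\begin{proof}
By (H2), we may assume that the edges in $O$ are very short. They are pairwise disjoint. So the sets $T\subseteq O$ contribute zero, whatever value $\Phi$ is given on them.

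Fix a non-empty set $T'$ of edges of $\mathcal G'$, and a $G_{T'}$-invariant completion of it. By the inverse of (M1), restore as $\Gamma$-edges those edges of $O$ which have shrunk to vertices of $T'$. Expand $c_\Gamma=c_A+c_P$ on each of them. This expansion is exact over $W$, by our choice of basis. Its terms are indexed by the set $S\subseteq O$ of edges which receive the label $P$.

The term indexed by $S$ is invariant under $G_{T'\cup S}$. By (M2) and Lemma \ref{complete}, it equals $Z(T'\cup S,\Phi)$ modulo $p|G_{T'\cup S}|$. Any subset of $O$ which does not occur in the expansion gives a graph $T'\cup S$ with a vertex of valence one. Summing over orbits proves the lemma.
\end{proof}

\section{Two decompositions of a torus}\label{s5}

This section is devoted to the following result, on which Theorem \ref{main} rests.

\begin{Theo}\label{core}
If $A\subseteq\Gamma$ is a graded stable extension of degree $a\ne0$ over any field, then $\dim\HH(\Gamma)=\dim\HH(A)$.
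\end{Theo}

Put $\delta=\dim\HH(\Gamma)-\dim\HH(A)$. Until the proof of the theorem at the end of the section, we keep the assumptions of Section \ref{s4} and fix a power $N>1$ of $p$.

\subsection{The square lattice}

Let $\Psi$ be a square matrix over $\F$, let $\tilde\Psi$ be any lift of it to $W$, and let $q$ be a power of $p$. Then
\begin{equation}\label{trace}
\tr(\tilde\Psi^q)\equiv t_q(\Psi):=\sum_\lambda[\lambda]^q\pmod{pq},
\end{equation}
where $[\lambda]$ runs through the Teichm\"uller representatives of the eigenvalues of $\Psi$, with multiplicities. Indeed, the expansion in the proof of Lemma \ref{moves}, for a cyclic group of order $q$, shows that the left side is independent of the lift modulo $pq$. After extending $\F$, we may take the lift to be conjugate to a triangular matrix with diagonal entries $[\lambda]$.

\begin{Prop}\label{square}
Let $\mathcal G$ be the standard square grid on $\R^2/N\Z^2$, with edges oriented upwards or to the right, and let $G=\Z^2/N\Z^2$. For every $G$-invariant marking, $\langle1\rangle_{\mathcal G}\equiv\delta\pmod{pN}$.
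\end{Prop}

\begin{proof}
{\bf Step (1).} Cut each edge of one orbit into two edges, and mark the two resulting orbits independently. Either of them can be shrunk by Lemma \ref{shrink}. Hence $\langle1\rangle_{\mathcal G}$ does not depend on the marking. We choose $\varphi=0$ on horizontal edges and $\varphi=\pi/2$ on vertical ones. As we work modulo $pN$, we may also replace $G$ by the group of vertical translations.

\smallskip
{\bf Step (2).} Let $\mathcal H=\HH(A,\Gamma\otimes_A\cdots\otimes_A\Gamma)$, with one factor for each column $i\in\Z/N$. Let $E_i$ and $\Pi_i$ be the projections acting on the $i$-th factor. Define $\rho_i$ on the factors $i$ and $i+1$ by $\gamma\otimes\gamma'\mapsto\gamma\kappa_P\gamma'$.

A set $T$ of edges determines an operator on $\mathcal H$ for each row. First apply $\rho_i$ for every edge of $T$ in that row joining the columns $i$ and $i+1$. Then, for each $i$, apply $\Pi_i$ if the edge going up from that row in column $i$ belongs to $T$, and $E_i$ otherwise. If the stabilizer of $T$ has order $q$, let $\Psi_T$ be the product of the operators of $N/q$ consecutive rows. We claim that
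\begin{equation}\label{transfer}
Z(T,1)\equiv t_q(\Psi_T)\pmod{pq}\qquad\mbox{for }T\ne\emptyset.
\end{equation}
If $T$ has a vertex of valence one, then $\Psi_T$ is nilpotent, because $E_i\Pi_i$, $\Pi_iE_i$, $E_i\rho_iE_i$ and $E_i\rho_{i-1}E_i$ vanish. In this case both sides are zero.

\smallskip
{\bf Step (3).} Suppose that $T$ has no such vertex. Keep the columns which meet $T$, and one more column if only one meets $T$. On a discarded factor, $\Psi_T$ only applies $E$. So omitting these factors does not change its non-zero eigenvalues. A column meeting $T$ either contains an edge of $T$ or has edges of $T$ on both sides. Hence every strip between consecutive kept columns contains a side of an edge of $T$.

Let $V$ be the tensor product over $\F$ of the remaining copies of $\Gamma$. By (\ref{formulas}), the operators $\rho_i$ and $\Pi_i$ are induced by the following operators on $V$:
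\begin{align*}
\rho^\sharp(\gamma\otimes\gamma')&=\sum\gamma\beta^*\theta''\otimes\theta'\beta\gamma',\\
\Pi^\sharp(\gamma_-\otimes\gamma\otimes\gamma_+)&=\sum\gamma_-\alpha\otimes\htau(\theta''\alpha^*\gamma\beta^*)\,\theta'\otimes\beta\gamma_+.
\end{align*}
If only two columns are kept, then $\alpha$ and $\beta$ act on the two sides of the same factor. Let $\Psi^\sharp$ be the resulting operator on $V$ which induces $\Psi_T$.

The kernel of the map from $V$ to the cyclic tensor product over $A$ is a sum of subspaces, one for each strip. The subspace of a strip is spanned by the relations $\gamma x\otimes\gamma'-\gamma\otimes x\gamma'$ with $x\in A$ in the two adjacent factors. Each of our operators preserves each of these subspaces. By (\ref{slide}), an operator whose edge has a side in a strip annihilates the subspace of that strip. So $\Psi^\sharp$ annihilates the kernel, and $t_q(\Psi^\sharp)=t_q(\Psi_T)$.

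Now draw the factors of $(\Psi^\sharp)^q$ one above another on the torus, joined by vertical $\Gamma$-edges, as follows:
\begin{itemize}
\item $E$ is a vertical $A$-edge;
\item $\rho^\sharp$ is a horizontal marked edge, with an $A$-edge just below it having the same ends;
\item $\Pi^\sharp$ is a vertical marked edge, with horizontal $A$-edges from its tail to the neighbouring kept columns on the left and on the right.
\end{itemize}
Each strip is thereby cut into discs with one marked side each, so we obtain a network. Consider a horizontal circle between two consecutive operators. In every face that it crosses, $\psi$ equals $\pi/2$ on the right boundary and $3\pi/2$ on the left boundary. It follows that $w=0$ at the upper end of every vertical edge, and that the other values of $w$ are those in the displayed formulas. Thus the state sum of this network is the trace of the $q$-th power of a lift of $\Psi^\sharp$. Contracting the $\Gamma$-edges by (M1) gives a completion of $T$, up to isotopy. Together with (\ref{trace}), this proves (\ref{transfer}).

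\smallskip
{\bf Step (4).} Lift $E_i$ and $\rho_i$ to matrices $\tilde E_i$ and $\tilde\rho_i$ over $W$, and lift $\Pi_i$ to $1-\tilde E_i$. For each $T$, take the trace of the product of the lifted operators over all $N$ rows, using a fixed order within a row. The sum of these traces over all $T$, including $T=\emptyset$, is $\tr\big((\prod_i(1+\tilde\rho_i))^N\big)$. By (\ref{trace}) and (\ref{transfer}),
$$\langle1\rangle_{\mathcal G}\equiv t_N(\Theta)-t_N\Big(\prod_iE_i\Big)\pmod{pN},\qquad\mbox{where }\Theta=\prod_i(1+\rho_i).$$
The operator $\prod_iE_i$ is a projection onto $\HH(A)$. The operator $\Theta$ inserts $\kappa$ between any two neighbouring factors. Since $\kappa$ commutes with $\Gamma$, the operator $\Theta$ factors through the surjective multiplication map $\mu:\mathcal H\to\HH(\Gamma)$, and $\mu\Theta=z^N\mu$. As $z-1$ is nilpotent, the only non-zero eigenvalue of $\Theta$ is $1$, with multiplicity $\dim\HH(\Gamma)$. The proposition follows.
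\end{proof}

\subsection{The hexagonal lattice}

\begin{Prop}\label{hex}
We have $6am^6\delta\equiv0\pmod{pN}$.
\end{Prop}

\begin{proof}
Let $u_1,u_2,u_3$ be the unit vectors with directions $30^\circ$, $150^\circ$ and $270^\circ$. Let $\Lambda$ be the lattice with basis $b_1=u_1-u_3$, $b_2=u_2-u_3$. Put $\T=\R^2/N\Lambda$ and $G=\Lambda/N\Lambda$. The segments from $\lambda$ to $\lambda+u_i$, for $\lambda\in\Lambda$, form a honeycomb. Cut each segment at its midpoint into two edges, both oriented away from the midpoint. The resulting graph $\mathcal G$ has six $G$-orbits of edges $O_i^\pm$, where $O_i^\pm$ is parallel to $u_i$. It has $m^6$ invariant markings, and we write $[\Phi]$ for the sum of $\langle\Phi\rangle_{\mathcal G}$ over all of them.

We need two deformations.

\smallskip
(a) Replace each $u_i$ by $u_i-su_3$, with $s$ going from $0$ to $1$. Then stretch the plane horizontally by the factor $\sqrt3$. The orbits $O_3^\pm$ shrink to points, and we obtain a subdivided square grid. The edges in $O_1^\pm$ turn through $15^\circ$, and those in $O_2^\pm$ through $-15^\circ$. Lemma \ref{shrink} applies, since $O_3^+$ and $O_3^-$ can be shrunk one after the other.

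(b) Delete $O_3^\pm$, and replace $u_i$ by $u_i-su_3$, with $s$ going from $0$ to $-1/2$. We obtain a family of horizontal circles, on which segments of types $1$ and $2$ alternate and have equal lengths. The edges in $O_1^\pm$ turn through $-30^\circ$, and those in $O_2^\pm$ through $30^\circ$.

\smallskip
Each Euclidean symmetry used below normalizes $G$ and permutes the invariant markings. So (H1) applies to the sums over all markings.

\smallskip
{\bf Step (1).} Let $\epsilon_j$ be the characteristic function of the states of period $j$. The function $j\mapsto[\epsilon_j]$ is invariant under the rotation of the honeycomb through $120^\circ$. By (a), it is also invariant under the rotation of the square grid through $90^\circ$. These rotations act on $\Lambda$ by
$$(b_1,b_2)\mapsto(b_2-b_1,-b_1)\qquad\mbox{and}\qquad(b_1,b_2)\mapsto(b_2,-b_1),$$
and they generate ${\rm SL}_2(\Z)$. The function has finite support, whereas each $j\ne0$ has an infinite orbit. Therefore $[\epsilon_j]=0$ for $j\neq0$. Apply (a), and shrink one half of each segment of the square grid. Proposition \ref{square} then gives
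\begin{equation}\label{total}
[\epsilon_0]=[1]\equiv m^6\delta\pmod{pN}.
\end{equation}

{\bf Step (2).} From now on, all observables are taken to be zero when $j\ne0$. We may also ignore the sets $T$ with a vertex of valence one. Each remaining $T$ is a union of whole segments and contains segments of at least two types. Let $\chi_i$ be $1$ if $T$ contains a segment of type $i$, and $0$ otherwise. Then
$$\epsilon_0=\chi_1\chi_2+\chi_2\chi_3(1-\chi_1)+\chi_3\chi_1(1-\chi_2).$$
Put $X=[\chi_1\chi_2]$ and $Y=[\chi_1\chi_2(1-\chi_3)]$. The rotation through $120^\circ$ shows that
\begin{equation}\label{xy}
[\epsilon_0]=X+2Y.
\end{equation}

{\bf Step (3).} When $\chi_i=1$, put
$$h_i=\max_{x\in T\cap O_i^+}h(x)+\max_{x\in T\cap O_i^-}h(x).$$
The differences $h_i-h_{i'}$ are $G$-invariant, and they lie in $\frac16\Z$ by (\ref{angle}). Put $\Delta=6(h_1-h_2)$.

The rotation through $120^\circ$ permutes $h_1-h_2$, $h_2-h_3$ and $h_3-h_1$, whose sum is zero. Hence
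\begin{equation}\label{r1}
3\,[\Delta\chi_1\chi_2\chi_3]=0.
\end{equation}
By (H2), the deformation (a) increases $h_1-h_2$ by $2a\cdot30/360=a/6$. The rotation of the square grid through $90^\circ$ interchanges the types $1$ and $2$, so it changes the sign of the new difference. Hence
\begin{equation}\label{r2}
2\,[(\Delta+a)\chi_1\chi_2]=0.
\end{equation}
The deformation (b) decreases $h_1-h_2$ by $2a\cdot60/360=a/3$. The translation of the horizontal circles by the length of one segment also interchanges the two types. Hence
\begin{equation}\label{r3}
2\,[(\Delta-2a)\chi_1\chi_2(1-\chi_3)]=0.
\end{equation}
From three times (\ref{r2}), subtract three times (\ref{r3}) and twice (\ref{r1}). The terms containing $\Delta$ cancel, and we are left with $6a(X+2Y)=0$ in $W/pN^2W$. Now (\ref{total}) and (\ref{xy}) finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
Over a finite field, Proposition \ref{hex} shows that the integer $6am^6\delta$ is divisible by every power of $p$. So $\delta=0$.

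Over an arbitrary field, fix homogeneous bases of $A$ and $P$. Choose a finitely generated subring of the field which contains the following elements:
\begin{itemize}
\item the structure constants of $\Gamma$, the coordinates of $1$, and the values of $\tau$ on the basis;
\item the coordinates of a representative of $\kappa$ and of a dual basis for the projective bimodule $P$;
\item the inverses of the Gram determinants of $\tau$ on $A$ and on $\Gamma$;
\item for each of the commutator maps of $A$ and $\Gamma$, the inverse of a non-zero minor of maximal size.
\end{itemize}
The residue field of this ring at a maximal ideal is finite. Reduction gives a graded stable extension of degree $a$ over that field, with the same value of $\delta$. Hence $\delta=0$.
\end{proof}

\section{Proof of the main result and applications}\label{s6}

We now combine the results of Sections \ref{s3} and \ref{s5}.

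\begin{proof}[Proof of Theorem \ref{main}]
(2) A simple-minded system splits into simple-minded systems over the non-simple blocks. So we may assume that $A$ is indecomposable and not simple. By Lemma \ref{regrade}, we may further assume that $A$ is graded Frobenius of non-zero degree. Suppose that the system has $r$ members. Propositions \ref{real} and \ref{gamma} give a graded stable extension $A\subseteq\Gamma$ of non-zero degree with $\ell(\Gamma)=r$. By Theorem \ref{core} and Lemma \ref{count}, we have $r=\ell(A)=s(A)$.

(1) We first check that the reductions in Lemma \ref{mv} preserve the hypothesis on $A$. They can be carried out block by block. A self-injective block with a node has radical square zero (see \cite[Chapter X, Section 1]{ARS}), and is therefore positively graded. A self-injective block without nodes is unchanged by both reductions, up to Morita equivalence. For a positively graded block, the ideals $I$ and $J$ in Lemma \ref{mv}(1) are graded, and $I$ lies in positive degrees because nodes are not projective. So the new algebra is positively graded. Its Frobenius part is positively graded too, since the idempotent can be chosen in degree zero.

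We may thus remove the nodes from $A$ and $B$, discard the simple blocks, and pass to Frobenius parts. This leaves $s(A)-s(B)$ unchanged and makes both algebras self-injective. By Lemma \ref{sms}, there is then a simple-minded system over $A$ with $s(B)$ members. Now apply (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Central idempotents of a graded algebra have degree zero, so the gradings below pass to blocks.

(1) The grading by path length is positive.

(2) Write $A=R\oplus\Hom_k(R,k)$, with the two summands in degrees $0$ and $1$. Then $(x,f)\mapsto f(1)$ is a Frobenius form of degree $1$.

(3) Let $p$ be the characteristic and $D$ the defect group. By \cite{Ku}, $A$ is Morita equivalent to a twisted group algebra of $D\rtimes K$, where $K$ is a $p'$-group and the cocycle is inflated from $K$. Decompose $D$ into a direct product of $K$-invariant homocyclic groups $D_i$ of exponents $q_i$ \cite[Theorem 5.2.2]{Go}. Choose a $K$-invariant complement $V_i$ to ${\rm rad}^2(kD_i)$ in ${\rm rad}(kD_i)$. The natural surjection
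$${\rm Sym}(V_i)/(v^{q_i}\mid v\in V_i)\longrightarrow kD_i$$
is bijective, by comparison of dimensions. Thus $kD$ has a $K$-invariant positive grading. Placing $K$ in degree zero, we obtain a positive grading on the twisted group algebra.

(4) A block of weight $w$ of a symmetric group is graded symmetric, with a symmetrizing form supported in degree $2w$ \cite[Corollary 6.18]{HM}. If $w=0$, the block is simple.
\end{proof}

\section{An example and open questions}\label{s7}

The assumption $a\ne0$ cannot be omitted from Theorem \ref{core}. Let $A=k$ have characteristic $p>0$, let $\Gamma=k^{p+1}$, and let $E$ be the sum of the coordinates. Then $E(1)=1$ and $z=1$, so we have a graded stable extension of degree zero. Here $\delta=p$. In particular, $\delta$ can vanish in the ground field without vanishing as an integer, which is why we worked with Witt vectors.

In this example, $A$ is semisimple. By Section \ref{s3} and Lemma \ref{mv}, a positive answer to the first question below would prove the Auslander--Reiten conjecture on stable equivalences for all algebras over $k$.

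\smallskip
{\bf Question 1.} Does $\dim\HH(\Gamma)=\dim\HH(A)$ hold for every stable extension in which $A$ is indecomposable and not simple?

\smallskip
Our height functions require an actual grading. A positive answer to the next question would extend Corollary \ref{cor}(3) to all blocks with a normal defect group.

\smallskip
{\bf Question 2.} Does Theorem \ref{main} hold for a self-injective algebra whose associated graded algebra, with respect to the radical filtration, is self-injective?

\end{document}
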